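\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathbf I}
\newcommand{\const}{\mathcal O(1)}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\tilde r}
\newcommand{\tl}{\tilde\lambda}
\newcommand{\mcU}{\mathcal U}
\newcommand{\mcP}{\mathcal P}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title[Resolution into elementary waves]{Resolution into elementary waves\\ for systems of conservation laws}
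\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the large-time behaviour of all solutions with small total variation of a strictly hyperbolic system $u_t+f(u)_x=\nu u_{xx}$, with no convexity assumption on the flux. For $\nu>0$ the solution converges, uniformly in space, to the superposition of rarefactions, shifted viscous shock profiles and contact layers prescribed by the Riemann problem between its end states. The speeds of the viscous waves converge in $L^1$. For $\nu=0$ the uniform convergence holds provided no field is linearly degenerate along an arc, and this condition cannot be removed. The main tool is a functional which measures the peaks of a wave family.
\end{abstract}

\maketitle

\section{Introduction}

We study the behaviour as $t\to+\infty$ of the solution $u\colon[0,+\infty)\times\R\to\R^n$ of
\begin{equation}\label{eq:syst}
u_t+f(u)_x=\nu u_{xx},\qquad u|_{t=0}=\bar u,
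\end{equation}
where the viscosity $\nu\geqslant0$ is fixed. The flux $f$ is smooth, and $A=Df$ has real distinct eigenvalues $\lambda_1<\dots<\lambda_n$, with unit eigenvectors $r_1,\dots,r_n$. The fields need not be genuinely nonlinear (GNL) or linearly degenerate (LD). We write $u^L=\bar u(-\infty)$ and $u^R=\bar u(+\infty)$. Throughout the paper $u^L$ lies in a fixed compact set and
\[
\TV(\bar u)\leqslant\delta,
\]
where $\delta>0$ is small, depending only on $f$ and on that set. Bianchini and Bressan \cite{BB} proved that for $\nu>0$ the solution is global, and that as $\nu\to0$ it converges to the trajectory $S_t\bar u$ of a Lipschitz semigroup. For $\nu=0$, \emph{solution} means this trajectory.

It has long been expected that $u$ eventually looks like the solution of the Riemann problem $(u^L,u^R)$, with the shocks replaced by travelling waves if $\nu>0$. For a general flux this Riemann solution may contain countably many shocks, possibly sonic, attached to rarefactions and to contact discontinuities. It is encoded by $n$ \emph{exact curves}, of lengths $s_1,\dots,s_n$, which are recalled in Section~\ref{s:exact}. We confirm the expectation in the two theorems below, which we first give informally.

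\begin{thmA}
Let $\nu>0$. As $t\to+\infty$ the following holds.
\begin{enumerate}[(i)]
\item \underline{Cancellation}: in each family the waves of one sign disappear, and the total strength of the $k$-waves tends to $|s_k|$.
\item \underline{Shape}: the distance in the $BV$ norm between $u(t,\cdot)$ and a monotone parametrization of the exact curves tends to zero.
\item \underline{Speed}: the speeds of the viscous waves converge in $L^1$ to the speeds in the Riemann solution.
\item \underline{Resolution}: uniformly in $x$, $u$ is asymptotic to the sum of the centred rarefactions of the Riemann solution, of shifted viscous profiles of its shocks, and of contact layers whose gradient tends to zero.
\end{enumerate}
\end{thmA}

\begin{thmB}
Let $\nu=0$, and assume that
\begin{equation}\label{eq:N}\tag{N}
\text{no $\lambda_k$ is constant on a nontrivial arc of an integral curve of $r_k$.}
\end{equation}
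As $t\to+\infty$ the following holds.
\begin{enumerate}[(i)]
\item \underline{Shape}: the uniform distance between $u(t,\cdot)$ and a monotone parametrization of the exact curves tends to zero.
\item \underline{Resolution}: uniformly in $x$, $u$ is asymptotic to the Riemann solution with its discontinuities displaced by $o(t)$.
\end{enumerate}
Without \eqref{eq:N} both conclusions fail for some data.
\end{thmB}

The precise statements are Theorems~\ref{thm:canc}, \ref{thm:visc}, \ref{thm:inv} and~\ref{thm:res}. If every field is GNL, or more generally has only inflections of finite order, there are no contact layers. In that case the asymptotic state is explicit up to one shift for each shock.

\subsection{On the stability of Riemann solutions}

For a scalar viscous law the question goes back to Il'in and Oleinik \cite{IO} for convex fluxes and to Weinberger \cite{W} for nonconvex ones. A sonic shock attached to a rarefaction is still a subject of current work \cite{KKS}.

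For viscous systems the waves have mostly been studied one type at a time. Shocks are treated in \cite{MN,Go,Liu85,SX}, and in \cite{Fr} for nonconvex modes. Rarefactions are treated in \cite{SZ} and recently in \cite{HHLX}, and contact waves in \cite{LX}. The combination of a shock with a rarefaction resisted for a long time. Kang, Vasseur and Wang \cite{KVW1,KVW2} settled it for the Navier--Stokes equations, whose fields are GNL or LD.

For an arbitrary system, \cite[Section 16]{BB} shows that $u(t,t\,\cdot)$ converges in $L^1$ to the Riemann solution. This says nothing about structures of width $o(t)$, so it neither identifies the shock layers nor excludes additional waves of fixed amplitude. We know of no earlier result of uniform convergence for general viscous $n\times n$ systems which allows shocks and rarefactions together, even when all fields are GNL.

For $\nu=0$ the classical results are due to Glimm and Lax \cite{GL} and to Liu \cite{Liu77} for GNL or LD fields. Liu \cite{Liu81} and Zumbrun \cite{Z} treat fields with nondegenerate inflections. These works also give information on decay rates or on the total variation, which we do not pursue. The point of Theorem~B is that it holds under the sharp condition~\eqref{eq:N}.

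\subsection{On interaction functionals}

Baitenov and Modena \cite{BM1,BM2} recently built, out of the exact curves, a local-in-time functional which controls the change of wavefront speed for an arbitrary flux. In \cite[Section 1.4]{BM1} they raise the question of controlling the speeds of viscous wavefronts. Theorem~A settles the asymptotic form of this question: the viscous speeds converge strongly, and the exact curves attract every small viscous solution. We do not bound the total variation in time of the viscous speeds, and we do not use their functional.

Interaction functionals show that little interaction takes place at large times. This is not enough for our purpose. Two waves of the same family, with opposite signs and equal speeds, form a \emph{peak} which can travel without interacting at all. Diffusion should flatten it. However, its two sides are pulled apart by all the other waves, whose strength tends to zero at an unknown rate.

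We therefore introduce a functional which measures the peaks of a family (Section~\ref{s:peak}). Its growth is controlled by the interactions, and it is dissipated by the viscosity. Once the peaks are gone, each family can be parametrized monotonically and the limit is identified by a convexity argument.

Several ingredients are borrowed. We rely on the gradient decomposition of \cite{BB}. Our functional contains a transversal weight of the kind used in \cite{Go,BLY}. We use Sturm's theorem on sign changes \cite{An}. For $\nu=0$ we differentiate along the scaling symmetry, as B\'enilan and Crandall \cite{BC} did for homogeneous equations. Lemma~\ref{l:char} is in the spirit of the uniqueness theory for wave fans in \cite{Bi,Da}.

\subsection{On the scope of the results}

Let $\nu=1$. By parabolic smoothing, $u(1,\cdot)$ has small variation whenever $\bar u$ is the sum of a map with small variation and a map which is small in $L^1\cap L^\infty$. Theorem~A therefore covers such data as well. Its proof never uses the conservation form, so it also applies to $u_t+A(u)u_x=\nu u_{xx}$.

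On the other hand, our viscosity matrix is the identity. The results of \cite{KVW1,KVW2}, which concern a physical viscosity and $H^1$ perturbations, are not contained in ours. We obtain no rates. We show that contact layers are monotone, flatten, and travel at the right speed, but we do not determine their profile on the scale $\sqrt t$.

\subsection{Structure of the paper}

Section~\ref{s:exact} recalls the exact curves and proves two lemmas used for both $\nu>0$ and $\nu=0$. Section~\ref{s:comp} collects the facts we need about viscous wave components. Section~\ref{s:peak} introduces the peak functional and proves that cancellation is complete. Section~\ref{s:visc} proves items (ii) and (iii) of Theorem~A, and Section~\ref{s:inv} proves item (i) of Theorem~B. The resolution is deduced in Section~\ref{s:res}. By rescaling we always take $\nu\in\{0,1\}$.

\subsection{Notation}
\begin{itemize}
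\item $\const$ is a quantity bounded in terms of $f$ and of the compact set of left states;
\item $o(1)$ is a quantity which tends to zero as $t\to+\infty$, at a rate which may depend on the solution;
\item $\lambda_k^*=\lambda_k(u^L)$;
\item $\I(s)$ is the closed interval with endpoints $0$ and $s$;
\item $\exp(\theta r_k)$ is the flow of the vector field $r_k$;
\item all norms are taken in the variable $x$.
\end{itemize}

\section{Exact curves and their properties}\label{s:exact}

\subsection{Definition}

We follow \cite[Sections 4 and 14]{BB}; see also \cite[Section 3.1]{BM2}. Near $(u^L,0,\lambda_k^*)$ there are smooth maps $\tr_k(u,v,\sigma)$ and $\tl_k(u,v,\sigma)$ such that
\begin{gather}
|\tr_k|=1,\qquad \tr_k(u,0,\sigma)=r_k(u),\qquad \tl_k(u,0,\sigma)=\lambda_k(u),\label{eq:tr}\\
(A(u)-\tl_k)\tr_k=v\big(\partial_u\tr_k\,\tr_k+(\tl_k-\sigma)\partial_v\tr_k\big).\label{eq:cm}
\end{gather}
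By \eqref{eq:cm}, every solution of $u'=v\tr_k$, $v'=(\tl_k-\sigma)v$ is a travelling profile of speed $\sigma$, that is, $u''=(A(u)-\sigma)u'$.

Let $u_0$ be close to $u^L$ and let $s\geqslant0$ be small. The \emph{exact curve} $\gamma_k(u_0,s)=(U,V,\Sigma)$ is the unique continuous map on $\I(s)$, with values near $(u^L,0,\lambda_k^*)$, such that
\begin{equation}\label{eq:exact}
U(\theta)=u_0+\int_0^\theta\tr_k(U,V,\Sigma),\qquad V=f_k-\conv f_k,\qquad \Sigma=(\conv f_k)'.
\end{equation}
Here $f_k(\theta)=\int_0^\theta\tl_k(U,V,\Sigma)$ is the \emph{reduced flux} and $\conv$ is the convex envelope on $\I(s)$. For $s<0$ the concave envelope is used instead.

There are unique small numbers $s_1,\dots,s_n$ such that the exact curves of these lengths, placed one after the other, join $u^L$ to $u^R$. From now on $\gamma_k=(U_k,V_k,\Sigma_k)$ and $f_k$ refer to these curves. The solution of the Riemann problem is
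\[
\omega(x/t)=u^L+\sum_k\int_{\{\Sigma_k\leqslant x/t\}}dU_k,\qquad dU_k:=\sgn(s_k)\,U_k'(\theta)\,d\theta .
\]

Every triple $(u,v,\sigma)$ which occurs below satisfies $|u-u^L|+|v|=\const\delta$. By \eqref{eq:tr} we can fix $c_0=\const$ such that $|\tl_k-\lambda_k^*|\leqslant c_0\delta$ at all of them. We put
\[
\Lambda_k=[\lambda_k^*-3c_0\delta,\ \lambda_k^*+3c_0\delta].
\]
These intervals are pairwise disjoint.

\subsection{A characterization}

\begin{lemma}\label{l:char}
Let $\hat u,\hat v$ be Lipschitz on $\I(s)$, with $|s|+|\hat u-u^L|+|\hat v|=\const\delta$, and let $\hat\sigma$ take values in $\Lambda_k$. Assume that
\begin{enumerate}[(a)]
\item $\hat u'=\tr_k(\hat u,\hat v,\hat\sigma)$ and $\hat v'=\tl_k(\hat u,\hat v,\hat\sigma)-\hat\sigma$ a.e.;
\item $s\hat v\geqslant0$ and $\hat v(0)=\hat v(s)=0$;
\item $s\hat\sigma$ is nondecreasing, and $\hat\sigma$ is constant on each component of $\{\hat v\ne0\}$.
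\end{enumerate}
Then $(\hat u,\hat v,\hat\sigma)=\gamma_k(\hat u(0),s)$ in the interior of $\I(s)$.
\end{lemma}

\begin{proof}
Let $s>0$; the other case is symmetric. Put $\hat f(\theta)=\int_0^\theta\tl_k(\hat u,\hat v,\hat\sigma)$ and $G=\hat f-\hat v$. Then $G'=\hat\sigma$, so $G$ is a convex minorant of $\hat f$. On each component of $\{G<\hat f\}$ it is affine and agrees with $\hat f$ at both ends. Hence $G=\conv\hat f$.

By (c) and \eqref{eq:tr} the integrand defining $\hat f$ is continuous. Thus $\hat f$ and its envelope are $C^1$, and $\hat\sigma$ is continuous. So $(\hat u,\hat v,\hat\sigma)$ is the solution of \eqref{eq:exact}.
\end{proof}

\subsection{An approximate entropy flux}

For $|u-u^L|+|z|=\const\delta$ define
\[
Q_k(u,z)=\int_0^z2\zeta\,\lambda_k\big(\exp((\zeta-z)r_k)\,u\big)\,d\zeta=\big(\lambda_k^*+\const\delta\big)z^2 .
\]

\begin{lemma}\label{l:flux}
If $u$ and $z$ are Lipschitz functions of one variable, then a.e.
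\[
Q_k(u,z)'=2z\lambda_k(u)z'+\const\,z^2\,|u'-r_k(u)z'|.
\]
\end{lemma}

\begin{proof}
A flow preserves its generator, so $\partial_zQ_k=2z\lambda_k(u)-\partial_uQ_k\cdot r_k(u)$. Moreover $\partial_uQ_k=\const z^2$.
\end{proof}

\subsection{Monotone parametrizations}

\begin{definition}
A \emph{monotone parametrization} is an $n$-tuple $\tau$ of right continuous maps $\tau_k\colon\R\to\I(s_k)$ with $|\tau_k|$ nondecreasing. The \emph{position} of the $k$-wave $\theta\in\I(s_k)$ is
\[
X_k(\theta)=\inf\{x:\ |\tau_k(x)|\geqslant|\theta|\}\in[-\infty,+\infty].
\]
The associated \emph{profile} is
\begin{equation}\label{eq:prof}
\mcU[\tau](x)=u^L+\sum_k\big(U_k(\tau_k(x))-U_k(0)\big)=u^L+\sum_k\int_{\{X_k\leqslant x\}}dU_k .
\end{equation}
\end{definition}

\section{Viscous wave components}\label{s:comp}

In Sections~\ref{s:comp}--\ref{s:visc} we have $\nu=1$. By parabolic regularity and the $BV$ bound of \cite{BB}, all derivatives of $u$ of positive order are bounded in $L^1\cap L^\infty$, uniformly for $t\geqslant1$.

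\subsection{The gradient decomposition}

Let $\delta_1>0$ be the small constant of \cite[Section 5]{BB}, which depends only on $f$. Let $\vartheta$ be the smooth cutoff used there, with $\vartheta(a)=a$ for $|a|\leqslant\delta_1$ and $\vartheta(a)=0$ for $|a|\geqslant3\delta_1$. We take $\delta\ll\delta_1$.

\begin{prop}[{\cite[Sections 5--10]{BB}}]\label{p:BB}
There is $t_0\geqslant1$ such that the following holds for $t\geqslant t_0$.
\begin{enumerate}[(i)]
\item One has
\[
u_x=\sum_kv_k\tr_k,\qquad u_t=\sum_k(w_k-\lambda_k^*v_k)\tr_k .
\]
Here and below $\tr_k,\tl_k$ are evaluated at $(u,v_k,\sigma_k)$, with $\sigma_k=\lambda_k^*-\vartheta(w_k/v_k)$. The scalars $v_k,w_k$ are $C^{1,1}$ functions of $(u,u_x,u_{xx})$ which vanish when $u_x=u_{xx}=0$.
\item The $L^1$ and $L^\infty$ norms of $v_k$ and $w_k$ are $\const\delta$.
\item The components solve
\begin{equation}\label{eq:vw}
v_{k,t}+(\tl_kv_k)_x-v_{k,xx}=\phi_k,\qquad w_{k,t}+(\tl_kw_k)_x-w_{k,xx}=\psi_k,
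\end{equation}
and $g(t):=\sum_k\big(\norm{\phi_k(t)}_{L^1}+\norm{\psi_k(t)}_{L^1}\big)$ is integrable on $[t_0,+\infty)$.
\item With $d_k=w_k-\vartheta(w_k/v_k)v_k$, the interaction rate
\[
\mathcal I=\sum_{j\ne k}|v_jv_k|+\sum_k|v_kw_{k,x}-w_kv_{k,x}|+\sum_k|v_{k,x}|\,|d_k|
\]
is integrable on $[t_0,+\infty)\times\R$.
\end{enumerate}
\end{prop}

By (i), the derivatives of $v_k,w_k$ up to order two are uniformly bounded in $L^1\cap L^\infty$. The coefficient $\tl_k$ is Lipschitz in $(t,x)$, because $\partial_\sigma\tl_k=\const v_k$.

Put $W_k(t,x)=\int_{-\infty}^xv_k$. Both $W_k$ and $W_{k,t}$ are bounded and continuous up to $x=\pm\infty$. From \eqref{eq:vw} and Kato's inequality,
\begin{gather}
W_{k,t}=v_{k,x}-\tl_kv_k+\Phi_k,\qquad|\Phi_k(t,x)|\leqslant g(t),\label{eq:W}\\
|v_k|_t+(\tl_k|v_k|)_x-|v_k|_{xx}\leqslant|\phi_k|.\label{eq:kato}
\end{gather}

\subsection{Basic estimates}

\begin{lemma}\label{l:e}
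Let $e_k=w_k-v_{k,x}+(\tl_k-\lambda_k^*)v_k$. Then $e_k=\const\,\mathcal I$, and
\[
\norm{e_k(t)}_{L^1}+\norm{(v_kw_{k,x}-w_kv_{k,x})(t)}_{L^1}=o(1).
\]
\end{lemma}

\begin{proof}
Insert the decomposition into $u_t+A(u)u_x=u_{xx}$. Using \eqref{eq:cm} and the identity $v_{k,x}-(\tl_k-\sigma_k)v_k=d_k-e_k$, we get
\[
\sum_ke_k\tr_k=\sum_kv_k\Big[\partial_u\tr_k\,(u_x-v_k\tr_k)+\partial_v\tr_k\,(d_k-e_k)+\partial_\sigma\tr_k\,\sigma_{k,x}\Big].
\]
Since $\partial_\sigma\tr_k=\const v_k$, the first and third terms contribute $\const\,\mathcal I$.

Where $d_k\neq0$ we have
\[
\delta_1|v_k|\leqslant|w_k|\leqslant|v_{k,x}|+c_0\delta|v_k|+|e_k|.
\]
Hence $|v_kd_k|\leqslant\const\big(|v_{k,x}d_k|+\delta|e_k|\big)$. Altogether $\sum_k|e_k|\leqslant\const\big(\mathcal I+\delta\sum_k|e_k|\big)$, which gives the first claim. The two norms in the second claim are integrable and Lipschitz in $t$, so they tend to zero.
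\end{proof}

\begin{lemma}[Separation of the families]\label{l:cone}
$\int_{\{x/t\notin\Lambda_k\}}|v_k|\,dx=o(1)$.
\end{lemma}

\begin{proof}
Let $c=c_0\delta$ and $\chi(t,x)=\min\{1,e^{c(x-(\lambda_k^*+2c)t-R)}\}$. Then $\chi_t+\tl_k\chi_x+\chi_{xx}\leqslant0$, and \eqref{eq:kato} gives $\frac{d}{dt}\int\chi|v_k|\leqslant g$.

Given $\eta>0$, choose $T$ with $\int_T^\infty g\leqslant\eta$, and then $R$ with $\int\chi|v_k|\leqslant\eta$ at time $T$. For large $t$ we have $\chi=1$ on $\{x>(\lambda_k^*+3c)t\}$. The integral of $|v_k|$ over this set is therefore at most $2\eta$. The left side of the cone is treated in the same way.
\end{proof}

\begin{lemma}[Few sign changes]\label{l:sturm}
Let $h$ be a linear combination of $v_k$ and $w_k$ with constant coefficients, and let $\eta>0$. There is $N$ with the following property. For all large $t$, every interval $J\subseteq\R$ can be split into at most $N$ intervals $J_i$ such that
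\[
\int_J|h(t,x)|\,dx\leqslant\eta+\sum_i\Big|\int_{J_i}h(t,x)\,dx\Big|.
\]
\end{lemma}

\begin{proof}
Choose $T$ so that the source in the equation for $h$ has $L^1$ norm at most $\eta/4$ on $[T,+\infty)\times\R$. Let $\bar h$ solve $\bar h_t+(\tl_k\bar h)_x=\bar h_{xx}$ for $t>T$, where $\bar h(T)$ is a polynomial times a Gaussian and $\norm{h(T)-\bar h(T)}_{L^1}\leqslant\eta/4$. By $L^1$ contraction, $\norm{h(t)-\bar h(t)}_{L^1}\leqslant\eta/2$ for all $t\geqslant T$.

The number of sign changes of $\bar h(t,\cdot)$ is finite at time $T$ and does not increase \cite{An}. Split $J$ into intervals $J_i$ on which $\bar h(t,\cdot)$ has constant sign. On each of them $\int|h|\leqslant|\int h|+2\int|h-\bar h|$.
\end{proof}

\section{The peak functional}\label{s:peak}

By \eqref{eq:vw} the limits $\hat s_k=\lim_{t\to\infty}\int v_k(t,x)\,dx$ exist. The following theorem gives item (i) of Theorem~A, since we show in Section~\ref{s:visc} that $\hat s_k=s_k$.

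\begin{theorem}[Complete cancellation]\label{thm:canc}
For every $k$, $\norm{v_k(t)}_{L^1}\to|\hat s_k|$ as $t\to+\infty$.
\end{theorem}

We fix $k$ and omit it from $v,W,\tl$.

\subsection{Definition of the functional}

The \emph{prominence} of $W(t,\cdot)$ at $x$ is
\[
P(t,x)=W(t,x)-m(t,x)\geqslant0,\qquad
m(t,x)=\max\Big\{\min_{[-\infty,x]}W(t,\cdot),\ \min_{[x,+\infty]}W(t,\cdot)\Big\}.
\]
It is positive exactly when $W$ takes smaller values on both sides of $x$. It is Lipschitz in $(t,x)$ and tends to zero as $x\to\pm\infty$, locally uniformly in $t$.

Given $T\geqslant t_0$ and $\eta>0$, define for $t\geqslant T$
\[
z=\Big(P-\eta-2\int_T^tg\Big)_+,\qquad
\rho=1+K\Big(\sum_{j>k}\int_{-\infty}^x|v_j|+\sum_{j<k}\int_x^{+\infty}|v_j|\Big).
\]
The constant $K=\const$ is fixed below. The function $z(t,\cdot)$ has compact support, and $z=\const\delta$.

\begin{definition}
The \emph{peak functional} is $\mcP(t)=\int\rho\,z^2\,dx$.
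\end{definition}

\subsection{The main estimate}

\begin{prop}\label{p:peak}
For a suitable $K=\const$ and $\delta\ll1$, for a.e. $t\geqslant T$,
\[
\mcP'(t)\leqslant-\norm{z_x(t)}_{L^2}^2+Kg(t)\,\mcP(t).
\]
\end{prop}

\begin{proof}
Put $b=\sum_{j\ne k}|v_j|$.

\emph{Step 1 (the inequality for $z$).} Suppose $P(t,x)>0$. Then neither of the two minima defining $m$ is attained at $x$, so $m(t,\cdot)$ is constant near $x$.

Each minimizer is either a local minimum of $W(t,\cdot)$ or one of the points $\pm\infty$. At such a point $v=0$ and $v_x\geqslant0$, so $W_t\geqslant-g$ by \eqref{eq:W}. The right time derivative of a minimum is the least value of $W_t$ over the minimizers. Hence $m_t\geqslant-g$ a.e. on $\{P>0\}$. Using \eqref{eq:W} again,
\begin{equation}\label{eq:z}
z_x=v,\qquad z_t\leqslant z_{xx}-\tl z_x\qquad\text{a.e. on }\{z>0\}.
\end{equation}

\emph{Step 2 (the transport term).} On $\{z>0\}$, \eqref{eq:tr} gives
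\[
\tl=\lambda_k(u)+\const|z_x|,\qquad |u_x-r_k(u)z_x|=\const(z_x^2+b).
\]
Write $Q_k(u,z)=\mu z^2$, with $|\mu-\lambda_k^*|=\const\delta$. By Lemma~\ref{l:flux},
\begin{equation}\label{eq:tp}
2z\tl z_x=(\mu z^2)_x+\const\big(\delta z_x^2+bz^2\big)\qquad\text{a.e. on }\R .
\end{equation}

\emph{Step 3 (the weight).} Integrating \eqref{eq:kato} over half lines, we get
\begin{align*}
\partial_t\int_{-\infty}^x|v_j|&\leqslant|v_j|_x-\tl_j|v_j|+\norm{\phi_j}_{L^1},\\
\partial_t\int_x^{+\infty}|v_j|&\leqslant-|v_j|_x+\tl_j|v_j|+\norm{\phi_j}_{L^1}.
\end{align*}
By strict hyperbolicity there is $c>0$, depending only on $f$ and the set of left states, such that $\tl_j-\mu\geqslant c$ for $j>k$ and $\mu-\tl_j\geqslant c$ for $j<k$. Therefore
\begin{equation}\label{eq:rho}
\rho_t+\mu\rho_x\leqslant\rho_{xx}-cKb+Kg,\qquad|\rho_x|\leqslant Kb .
\end{equation}

\emph{Step 4 (conclusion).} Assume that $K\delta$ is so small that $1\leqslant\rho\leqslant2$. We use \eqref{eq:z} and \eqref{eq:tp}, integrate by parts on the components of $\{z>0\}$, and then use \eqref{eq:rho}. With $C=\const$ independent of $K$,
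\begin{align*}
\mcP'&\leqslant\int(\rho_t+\mu\rho_x)z^2-2\rho z_x^2-2\rho_xzz_x+C\delta z_x^2+Cbz^2\,dx\\
&\leqslant\int-(2-C\delta)z_x^2-4\rho_xzz_x+(C-cK)bz^2\,dx+Kg\,\mcP .
\end{align*}
Since $b=\const\delta$, we have $|4\rho_xzz_x|\leqslant\frac12z_x^2+\const K^2\delta\,bz^2$. Choose $K=(C+1)/c$ and then $\delta$ small.
\end{proof}

\begin{corollary}\label{c:peak}
The prominences of $W(t,\cdot)$ and of $-W(t,\cdot)$ tend to zero uniformly in $x$.
\end{corollary}

\begin{proof}
By Gronwall's lemma, $\mcP$ is bounded and $\norm{z_x}_{L^2}^2$ is integrable in time. So
\[
\norm z_{L^\infty}^4\leqslant\norm z_{L^2}^2\norm{z_x}_{L^2}^2
\]
is integrable as well. As $\norm{z(t)}_{L^\infty}$ is uniformly continuous, it tends to zero. Thus
\[
\limsup_{t\to\infty}\norm{P(t)}_{L^\infty}\leqslant\eta+2\int_T^\infty g,
\]
and the right-hand side is arbitrarily small. For $-W$ one has $z_x=-v$, and the same proof works with $Q_k(u,-z)$ in Step~2.
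\end{proof}

\subsection{Proof of Theorem~\ref{thm:canc}}

Suppose $\hat s_k\geqslant0$; otherwise replace $W$ by $-W$. Corollary~\ref{c:peak} gives, uniformly for $x_1<x_2$,
\[
W(x_1)\leqslant\max\{0,W(x_2)\}+o(1),\qquad W(x_2)\geqslant\min\{0,W(+\infty)\}-o(1)\geqslant-o(1).
\]
Hence the integral of $v$ over any interval is at least $-o(1)$. Lemma~\ref{l:sturm}, with $h=v$ and $J=\R$, now yields
\[
\norm{v(t)}_{L^1}\leqslant\eta+\int v(t,x)\,dx+2N\,o(1).
\]
Let $t\to+\infty$, and then $\eta\to0$. \qed

\section{Convergence to the exact curves}\label{s:visc}

Items (ii) and (iii) of Theorem~A have the following precise form.

\begin{theorem}[Shape and speed]\label{thm:visc}
Let $\nu=1$. Then $\hat s_k=s_k$. For large $t$ there are monotone parametrizations $\tau(t,\cdot)$, of class $C^1$ in $x$, such that as $t\to+\infty$:
\begin{enumerate}[(a)]
\item $\norm{u-\mcU[\tau]}_{L^\infty}+\TV\big(u-\mcU[\tau]\big)\to0$;
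\item $\norm{\tau_{k,x}-V_k(\tau_k)}_{L^\infty}\to0$;
\item $X_k(t,\theta)/t\to\Sigma_k(\theta)$ for every $\theta$ in the interior of $\I(s_k)$;
\item $\norm{u_t+\sum_k\Sigma_k(\tau_k)\,\partial_xU_k(\tau_k)}_{L^1}\to0$.
\end{enumerate}
\end{theorem}

We define
\[
\tau_k(t,x)=\frac{\hat s_k}{\norm{v_k(t)}_{L^1}}\int_{-\infty}^x|v_k|,
\]
with $\tau_k=0$ if $\hat s_k=0$. Let $X_k(t,\cdot)$ be the corresponding positions on $\I(\hat s_k)$. By Theorem~\ref{thm:canc} and the uniform Lipschitz bound on $v_k$,
\begin{equation}\label{eq:tau}
\norm{\tau_{k,x}-v_k}_{L^1}+\norm{\tau_{k,x}-v_k}_{L^\infty}+\norm{\tau_k-W_k}_{L^\infty}=o(1).
\end{equation}

In the next two subsections we omit the index $k$ when possible and assume $\hat s>0$. The case $\hat s<0$ is symmetric, and there is nothing to prove there if $\hat s=0$. For a function $h(t,x)$ we write $h\circ X$ for $\theta\mapsto h(t,X(t,\theta))$. By \eqref{eq:tau}, for bounded $h$ and continuous $\zeta$,
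\begin{equation}\label{eq:cv}
\int\zeta(W)\,h\,v\,dx=\int_0^{\hat s}\zeta\;h\circ X\,d\theta+o(1).
\end{equation}

\subsection{Asymptotic speeds}

\begin{prop}\label{p:speed}
There is a nondecreasing function $\hat\sigma\colon(0,\hat s)\to\Lambda_k$ such that $X(t,\theta)/t\to\hat\sigma(\theta)$ at its continuity points, and
\begin{equation}\label{eq:weak}
\int\zeta(W)\,w\,dx\longrightarrow\int_0^{\hat s}\zeta\,(\lambda^*-\hat\sigma)\,d\theta\qquad\text{for all }\zeta\in C_c^\infty(0,\hat s).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:vw} and \eqref{eq:W},
\[
\frac d{dt}\int\zeta(W)w\,dx=\int\zeta'(W)\big(wv_x-vw_x+\Phi w\big)+\zeta(W)\psi\,dx .
\]
The right-hand side is integrable in time. So the left-hand side of \eqref{eq:weak} has a limit, which we call $\mathcal L(\zeta)$.

By Lemma~\ref{l:cone}, for large $t$ the function $\zeta(W)$ vanishes outside $t\Lambda_k$. Let $Z(\theta)=\int_0^\theta\zeta$ and
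\[
H(t)=\int\big(Z(W)-Z(\hat s)\mathbf 1_{\{x>0\}}\big)\,dx=-\int x\,\zeta(W)\,v\,dx .
\]
Since $W_t=w-\lambda^*v-e+\Phi$, Lemma~\ref{l:e} gives
\[
H'(t)=\int\zeta(W)W_t\,dx=\mathcal L(\zeta)-\lambda^*\int\zeta+o(1)+\int\zeta(W)\Phi\,dx .
\]
The last term is bounded by a multiple of $tg(t)$. As $g$ is integrable, $\int_{t_0}^tt'g(t')\,dt'=o(t)$. Dividing $H$ by $t$ and using \eqref{eq:cv} with $h=x/t$ on $t\Lambda_k$, we obtain
\[
\int_0^{\hat s}\zeta(\theta)\frac{X(t,\theta)}t\,d\theta\longrightarrow\lambda^*\int\zeta-\mathcal L(\zeta).
\]
So the nondecreasing functions $X(t,\cdot)/t$ converge in distributions. On each compact subinterval they eventually take values in $\Lambda_k$. Their limit $\hat\sigma$ has the stated properties.
\end{proof}

\subsection{Identification of the limit}

\begin{prop}\label{p:shape}
One has $\hat s_k=s_k$ and $\hat\sigma_k=\Sigma_k$ for all $k$. Moreover $\norm{v_k-V_k(\tau_k)}_{L^\infty}=o(1)$, and in the interior of $\I(s_k)$
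\[
u\circ X_k\to U_k,\qquad\tr_k\circ X_k\to\tr_k(\gamma_k),\qquad\tl_k\circ X_k\to\tl_k(\gamma_k)
\]
pointwise.
\end{prop}

\begin{proof}
It suffices to show that every sequence $t_i\to+\infty$ has a subsequence along which the claims hold.

\emph{Step 1 (compactness).} The derivative $(v^2)_x$ is bounded by a multiple of $|v|$, hence of $\tau_x$. Therefore $|v|$ is a function of $\tau$ which is uniformly H\"older continuous and vanishes at $0$ and $\hat s$. The negative part of $v$ tends to zero uniformly. Along a subsequence, then,
\[
\norm{v-\hat v(\tau)}_{L^\infty}\to0,
\]
where $\hat v\geqslant0$ is continuous and $\hat v(0)=\hat v(\hat s)=0$.

We may also assume that, for every $j$, the equi-Lipschitz functions $\int_0^\theta\tr_j\circ X_j$ converge uniformly to some $p_j$. By \eqref{eq:tau},
\[
u(t_i,x)=u^L+\sum_jp_j(\tau_j(t_i,x))+o(1)
\]
uniformly in $x$. Lemma~\ref{l:cone} then gives, in the interior of $\I(\hat s_k)$,
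\begin{equation}\label{eq:chain}
u\circ X_k\to\hat u_k:=u^L+\sum_{j<k}p_j(\hat s_j)+p_k,\qquad\text{while}\qquad u^R=u^L+\sum_jp_j(\hat s_j).
\end{equation}

\emph{Step 2 (the speed is locally constant where $\hat v>0$).} Let $I$ be a compact interval in $\{\hat v>0\}$. For large $i$, $v$ is bounded away from zero on the interval $\tau^{-1}(I)$. Since $(w/v)_x=(vw_x-wv_x)/v^2$, Lemma~\ref{l:e} shows that the oscillation of $w/v$ there tends to zero.

Apply \eqref{eq:weak} with $\zeta$ supported in $I$. It follows that $\hat\sigma$ is constant in the interior of $I$ and that $w/v\to\lambda^*-\hat\sigma$ there. As $|\lambda^*-\hat\sigma|\leqslant3c_0\delta<\delta_1$, the cutoff is inactive, and $\sigma\circ X\to\hat\sigma$ on $\{\hat v>0\}$.

Where $\hat v=0$ the value of $\sigma$ is irrelevant, by \eqref{eq:tr}. Hence, pointwise and boundedly,
\[
\tr\circ X\to\tr(\hat u,\hat v,\hat\sigma),\qquad\tl\circ X\to\tl(\hat u,\hat v,\hat\sigma).
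\]
In particular $\hat u'=\tr(\hat u,\hat v,\hat\sigma)$.

\emph{Step 3 (the equation for $\hat v$).} For $\zeta\in C_c^\infty(0,\hat s)$,
\[
-\int\zeta'(W)v^2\,dx=\int\zeta(W)v_x\,dx=\int\zeta(W)\big(w+(\tl-\lambda^*)v-e\big)\,dx .
\]
We pass to the limit by \eqref{eq:cv}, \eqref{eq:weak} and Lemma~\ref{l:e}. This gives $\hat v'=\tl(\hat u,\hat v,\hat\sigma)-\hat\sigma$.

\emph{Step 4 (conclusion).} By Lemma~\ref{l:char}, $(\hat u_k,\hat v_k,\hat\sigma_k)$ is an exact curve of length $\hat s_k$. By \eqref{eq:chain} these curves, placed one after the other, join $u^L$ to $u^R$. By uniqueness they are the curves $\gamma_k$, and $\hat s_k=s_k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:visc}}

Items (b) and (c) follow from \eqref{eq:tau} and Propositions~\ref{p:speed} and~\ref{p:shape}. Next,
\begin{equation}\label{eq:bv}
\norm{v_k\tr_k-\partial_xU_k(\tau_k)}_{L^1}\leqslant\norm{v_k-\tau_{k,x}}_{L^1}+\int_{\I(s_k)}\big|\tr_k\circ X_k-\tr_k(\gamma_k)\big|\,d\theta=o(1).
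\end{equation}
Summing over $k$ proves (a), because $u$ and $\mcU[\tau]$ agree at $-\infty$.

It remains to prove (d). By Lemma~\ref{l:e}, Proposition~\ref{p:shape} and \eqref{eq:exact}, uniformly in $x$,
\[
\int_{-\infty}^xw_k=v_k-\int_{-\infty}^x(\tl_k-\lambda_k^*)v_k+o(1)=\int_0^{\tau_k}(\lambda_k^*-\Sigma_k)\,d\theta+o(1).
\]
Given $\eta'>0$, split $\I(s_k)$ into finitely many intervals $I$, on each of which $\Sigma_k$ differs from a constant $c_I$ by at most $\eta'$. The primitive of $h=w_k+(c_I-\lambda_k^*)v_k$ is $\int_0^{\tau_k}(c_I-\Sigma_k)+o(1)$. Lemma~\ref{l:sturm}, applied on $J=\tau_k^{-1}(I)$ with $\eta$ arbitrarily small, gives
\[
\limsup_{t\to\infty}\int_J|h|\leqslant\eta'|I| .
\]
Summing over $I$ and letting $\eta'\to0$, we find
\[
\norm{w_k+(\Sigma_k(\tau_k)-\lambda_k^*)v_k}_{L^1}=o(1).
\]
Together with the formula for $u_t$ in Proposition~\ref{p:BB} and with \eqref{eq:bv}, this is (d). \qed

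\section{The inviscid case}\label{s:inv}

In this section $\nu=0$ and $u(t,\cdot)=S_t\bar u$ is taken right continuous. Item (i) of Theorem~B reads as follows.

\begin{theorem}[Inviscid shape]\label{thm:inv}
Assume \eqref{eq:N}. There are monotone parametrizations $\tau(t,\cdot)$ such that, as $t\to+\infty$,
\[
\norm{u-\mcU[\tau]}_{L^\infty}\to0,\qquad\norm{V_k(\tau_k)}_{L^\infty}\to0,\qquad X_k(t,\theta)/t\to\Sigma_k(\theta)
\]
for every $k$ and every $\theta$ in the interior of $\I(s_k)$.
\end{theorem}

\begin{remark}
Condition \eqref{eq:N} cannot be dropped. Suppose $\lambda_k$ is constant on an arc of an integral curve of $r_k$, and let $u^L\neq u^M$ be nearby points of that arc. Then $\bar u=u^L+(u^M-u^L)\mathbf 1_{[0,1)}$ travels with speed $\lambda_k$ without changing shape, although the Riemann solution is constant.
\end{remark}

We first show that $u$ is asymptotically self-similar in a strong norm. We then pass to the limit in its graph.

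\subsection{Asymptotic self-similarity}

We use three facts from \cite[Sections 13--15]{BB}.
\begin{itemize}
\item The semigroup commutes with translations and with the scaling $(t,x)\mapsto(\kappa t,\kappa x)$.
\item It solves Riemann problems as described in Section~\ref{s:exact}.
\item There are constants $L,\beta$ such that
\begin{equation}\label{eq:loc}
\int_a^b|S_t\bar u-S_t\bar v|\,dx\leqslant L\int_{a-\beta t}^{b+\beta t}|\bar u-\bar v|\,dx .
\end{equation}
\end{itemize}
Fix $M\geqslant\beta+1$ such that every $\Lambda_k$ lies in $(-M,M)$. Applying \eqref{eq:loc} to translates of $\bar u$, we see that
\begin{equation}\label{eq:tail}
\TV\big(u(t,\cdot);\{|x|\geqslant Mt\}\big)=o(1).
\end{equation}

For a.e. $t$, every jump $x_\alpha$ of $u(t,\cdot)$ is an approximate jump point of the $BV$ function $u$, with some speed $\sigma_\alpha$. By \eqref{eq:loc}, the blow-up of $u$ at such a point coincides, forward in time, with a Riemann solution. Hence the jump $[u]_\alpha$ is resolved by a single exact curve, along which $\Sigma\equiv\sigma_\alpha$.

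\begin{prop}\label{p:vir}
Let $m(t)=\int_{|x|\leqslant2(M+\beta)t}|x|\,|\bar u_x|(dx)$. Then $m(t)=o(t)$, and for a.e. $t$
\[
\int_{|x|<Mt}\big|(x-tA(u))\,u_x^{\rm cont}\big|+\sum_{|x_\alpha|<Mt}|x_\alpha-t\sigma_\alpha|\,\big|[u]_\alpha\big|\leqslant L\,m(t).
\]
\end{prop}

\begin{proof}
The first claim follows by dominated convergence. For $1<\kappa<2$, scaling and \eqref{eq:loc} give
\[
\int_{|x|<Mt}|u(\kappa t,\kappa x)-u(t,x)|\,dx\leqslant L\int_{|x|<(M+\beta)t}|\bar u(\kappa x)-\bar u(x)|\,dx\leqslant L(\kappa-1)m(t).
\]
Divide by $\kappa-1$ and let $\kappa\to1$. The measure $xu_x+tu_t=xu_x-tf(u)_x$ then has mass at most $L\int_{t_1}^{t_2}m$ on $\{t_1<t<t_2,\ |x|<Mt\}$. So a.e. time slice of it has mass at most $Lm(t)$. The chain rule and the Rankine--Hugoniot condition give the stated form.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:inv}}

Let $d(t)$ be the infimum, over all monotone parametrizations, of
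\[
\norm{u(t)-\mcU[\tau]}_{L^\infty}+\sum_k\norm{V_k(\tau_k)}_{L^\infty}+\sum_k\int_{\I(s_k)}\min\{1,|X_k/t-\Sigma_k|\}\,d\theta .
\]
Since $X_k$ is monotone and $\Sigma_k$ is continuous, it is enough to prove that $d(t)\to0$. By Helly's theorem $d$ is lower semicontinuous. We may therefore consider only sequences $t_i\to+\infty$ of times at which the statements of the previous subsection hold. We show that $d(t_i)\to0$ along a subsequence.

\emph{Step 1 (completed graphs).} Consider $u^i(\xi)=u(t_i,t_i\xi)$ on $(-M,M)$. Let $\mu_k$ be its $k$-th wave measure. Its continuous part is the $r_k(u^i)$-component of the continuous part of $u^i_\xi$, and its atom at a $k$-jump is the length of the corresponding exact curve.

Fill each jump with its exact curve, and parametrize the resulting graph by the primitive $\varsigma$ of $d\xi+\sum_k|\mu_k|$. We obtain functions $\xi,u,W_k,v_k,\sigma_k$ of $\varsigma$, defined as follows.
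\begin{itemize}
\item $W_k$ is the accumulated signed strength of the $k$-waves.
\item Inside a $k$-jump, $(u,v_k,\sigma_k)$ runs through the exact curve.
\item Elsewhere $v_k=0$ and $\sigma_k=\lambda_k(u)$.
\end{itemize}
We extend them by constants to a common interval $[0,\varsigma^*]$. The functions $\xi,u,W_k,v_k$ are Lipschitz uniformly in $i$, and $v_k$ vanishes at both ends. Almost everywhere,
\begin{equation}\label{eq:graph}
u'=\sum_k\tr_kW_k',\qquad v_k'=(\tl_k-\sigma_k)W_k',\qquad v_kW_k'\geqslant0,\qquad v_k\xi'=0,\qquad\xi'\geqslant0 .
\end{equation}
By Proposition~\ref{p:vir},
\begin{equation}\label{eq:ss}
\int|\xi-\sigma_k|\,|W_k'|\,d\varsigma\leqslant\const\,m(t_i)/t_i\to0 .
\end{equation}

\emph{Step 2 (the limit).} Along a subsequence, $\xi,u,W_k,v_k$ converge uniformly and their derivatives converge weakly$^*$. We use the same letters for the limits.

By \eqref{eq:ss} we may replace $\sigma_k$ in \eqref{eq:graph} by the projection of $\xi$ on $\Lambda_k$, with an error that vanishes in $L^1$. After this replacement all coefficients converge uniformly, so \eqref{eq:graph} passes to the limit. Also by \eqref{eq:ss}, $W_k'=0$ outside the interval $I_k=\xi^{-1}(\Lambda_k)$. Hence $v_k=0$ outside $I_k$ and at its ends. On $I_k$ only the $k$-th family is present, and $\sigma_k=\xi$. By \eqref{eq:tail}, $u(0)=u^L$ and $u(\varsigma^*)=u^R$.

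\emph{Step 3 (there are no peaks).} Suppose that $W_k$ is not monotone. Then there are a nontrivial interval $J\subseteq I_k$ and a constant $a$ such that $z=W_k-a$ vanishes at the ends of $J$ and nowhere inside. Put $D=\int_Jv_kW_k'=\int_J|v_k||z'|$. By \eqref{eq:graph},
\[
0=\int_J(zv_k)'=D+\int_Jz\tl_kz'+\frac12\int_Jz^2\xi'.
\]
On $J$ we have $\tl_k=\lambda_k(u)+\const|v_k|$ and $|u'-r_k(u)z'|=\const|v_k||z'|$. Lemma~\ref{l:flux} thus gives $\int_Jz\tl_kz'=\const\delta D$. It follows that $D=0$ and that $\xi$ is constant on $J$.

Now $(v_k^2)'=2(\tl_k-\xi)v_kW_k'=0$, so $v_k$ is constant on $J$. This constant is zero, since $D=0$ and $z$ is not constant. Therefore $u=\exp(zr_k)u_0$ on $J$ for some $u_0$, and $(\lambda_k(u)-\xi)z'=0$. This means that $\lambda_k(\exp(\theta r_k)u_0)=\xi$ for all $\theta$ in the range of $z$, which contradicts \eqref{eq:N}.

\emph{Step 4 (conclusion).} Since $W_k$ is monotone, on $I_k$ we may regard $u$ and $v_k$ as Lipschitz functions of $\theta=W_k$, and $\xi$ as a monotone function of $\theta$. By \eqref{eq:graph} they satisfy the assumptions of Lemma~\ref{l:char}. The resulting exact curves join $u^L$ to $u^R$, so they are the curves $\gamma_k$. In particular
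\[
u=u^L+\sum_k\big(U_k(W_k)-U_k(0)\big),\qquad v_k=V_k(W_k),
\]
and $\xi=\Sigma_k(\theta)$ whenever $W_k$ takes the value $\theta$ at a single point.

For $|x|<Mt_i$, let $\varsigma_i(x)$ be the parameter of the point $(x/t_i,u(t_i,x))$ on the $i$-th graph. All the functions $v_k$ of that graph vanish there. Put $\tau_k(x)=W_k(\varsigma_i(x))$, with $W_k$ the limit function, and extend it by $0$ on the left and by $s_k$ on the right. By the uniform convergence in Step~2 and by \eqref{eq:tail}, each term in the definition of $d(t_i)$ tends to zero. \qed

\section{Resolution into elementary waves}\label{s:res}

We finally translate Theorems~\ref{thm:visc} and~\ref{thm:inv} into statements about waves. We split $\I(s_k)$ into three parts.
\begin{itemize}
\item The \emph{bridges} (the term is from \cite{BM1}) are the components of $\{V_k\neq0\}$. On a bridge $B$ the speed $\Sigma_k$ has a constant value $\sigma_B$.
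\item The \emph{rarefaction set} $\mathcal R_k$ consists of the points at which $\Sigma_k$ takes a value that it takes nowhere else.
\item The \emph{contact set} $\mathcal C_k$ is the remainder.
\end{itemize}
The continuous part of the Riemann solution is
\[
R(\xi)=u^L+\sum_k\int_{\mathcal R_k\cap\{\Sigma_k\leqslant\xi\}}dU_k .
\]
For a bridge $B$ of the $k$-th family, let $u_B^-,u_B^+$ be its left and right states and let $\theta_B$ be its midpoint.

If $\nu=1$, let $\varphi_B\colon\R\to B$ solve $\varphi_B'=V_k(\varphi_B)$, $\varphi_B(0)=\theta_B$. It is a bijection, since $V_k$ is Lipschitz. By \eqref{eq:cm}, $\Pi_B=U_k\circ\varphi_B$ is the viscous profile joining $u_B^-$ to $u_B^+$ with speed $\sigma_B$. If $\nu=0$, let $\Pi_B$ be the step function equal to $u_B^-$ for $x<0$ and to $u_B^+$ for $x\geqslant0$.

Finally, with the positions $X_k$ given by Theorem~\ref{thm:visc} or Theorem~\ref{thm:inv}, define the \emph{contact layer}
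\[
\mathcal D(t,x)=\sum_k\int_{\mathcal C_k\cap\{X_k(t,\cdot)\leqslant x\}}dU_k .
\]

\begin{theorem}[Resolution]\label{thm:res}
Let $\nu=1$, or let $\nu=0$ and assume \eqref{eq:N}. There are shifts $\xi_B(t)$, with $\xi_B(t)/t\to\sigma_B$, such that
\begin{equation}\label{eq:res}
\lim_{t\to+\infty}\ \sup_{x\in\R}\Big|u(t,x)-R(x/t)-\sum_B\big(\Pi_B(x-\xi_B(t))-u_B^-\big)-\mathcal D(t,x)\Big|=0 .
\end{equation}
The sum runs over all bridges of all families. Moreover:
\begin{enumerate}[(a)]
\item if $\nu=1$, then $\norm{\mathcal D_x(t)}_{L^\infty}\to0$ and $u(t,\xi_B(t)+\cdot)\to\Pi_B$ in $C^2_{\rm loc}$, and the shifts can be chosen so that $\dot\xi_B(t)\to\sigma_B$;
\item if for each $k$ and each state some derivative $(r_k\cdot\nabla)^j\lambda_k$, $j\geqslant1$, is nonzero, then \eqref{eq:N} holds and $\mathcal D\equiv0$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may replace $u$ by $\mcU[\tau]$ in \eqref{eq:res}, and we split the integrals in \eqref{eq:prof} according to the three parts of $\I(s_k)$. The contact sets give $\mathcal D$.

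We use the following elementary fact. Suppose that $Y_t\to Y$ a.e. on a set $E$ of finite measure, and that every level set of $Y$ in $E$ is null. Then
\begin{equation}\label{eq:polya}
\sup_x\int_E\big|\mathbf 1_{\{Y_t\leqslant x\}}-\mathbf 1_{\{Y\leqslant x\}}\big|\,d\theta\to0 .
\end{equation}
Indeed, for every $\eta>0$ the integrand vanishes outside $\{|Y_t-Y|>\eta\}\cup\{|Y-x|\leqslant\eta\}$.

On $\mathcal R_k$ we apply \eqref{eq:polya} with $Y_t=X_k/t$ and $Y=\Sigma_k$. This produces the term $R(x/t)$.

On a bridge put $\xi_B(t)=X_k(t,\theta_B)$, so that $\xi_B(t)/t\to\sigma_B$. If $\nu=1$, Theorem~\ref{thm:visc}(b) gives
\[
X_k(t,\theta)-\xi_B(t)\longrightarrow\int_{\theta_B}^\theta\frac{d\theta'}{V_k(\theta')}=\varphi_B^{-1}(\theta)\qquad(\theta\in B),
\]
and we apply \eqref{eq:polya} again. If $\nu=0$, then $V_k(\tau_k)\to0$ uniformly, so $\tau_k(t,\cdot)$ eventually omits any given compact subinterval of $B$. Hence $X_k(t,\theta)=\xi_B(t)$ for each $\theta\in B$ and large $t$.

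In both cases the contribution of $B$ differs from $\Pi_B(x-\xi_B(t))-u_B^-$ by $o(1)$, uniformly in $x$. The difference is also at most $2|B|$. Summing over the bridges by dominated convergence proves \eqref{eq:res}.

We prove (a). Since $V_k=0$ on $\mathcal C_k$, Theorem~\ref{thm:visc}(b) gives $\norm{\mathcal D_x}_{L^\infty}\to0$. Since $u\circ X_k\to U_k$, the translates $u(t,\xi_B(t)+\cdot)$ converge to $\Pi_B$ locally uniformly. By the bounds on the derivatives they converge in $C^2_{\rm loc}$.

As $\Pi_B'(0)\neq0$, for large $t$ we can change $\xi_B(t)$ by $o(1)$ so that
\[
\langle\Pi_B'(0),\,u(t,\xi_B(t))-\Pi_B(0)\rangle=0 .
\]
This does not affect \eqref{eq:res}. At the point $(t,\xi_B(t))$ we have $u_x\to\Pi_B'(0)$ and $u_t=u_{xx}-A(u)u_x\to-\sigma_B\Pi_B'(0)$. The implicit function theorem gives $\dot\xi_B\to\sigma_B$.

We prove (b). Condition \eqref{eq:N} is immediate. At interior points of $\I(s_k)$ which belong to $\mathcal C_k$ we have $V_k=0$, hence $U_k'=r_k(U_k)$ and $\lambda_k(U_k)=\Sigma_k$. Moreover $\mathcal C_k$ is covered by countably many intervals on which $\Sigma_k$ is constant. A Lipschitz function has zero derivative a.e. on each of its level sets. Applying this repeatedly, we find that $(r_k\cdot\nabla)^j\lambda_k(U_k)=0$ a.e. on $\mathcal C_k$ for every $j\geqslant1$. So $\mathcal C_k$ is a null set.
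\end{proof}

\end{document}
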